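\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}

\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\g{\gamma}
\def\k{\kappa}
\def\z{\zeta}
\def\l{\lambda}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\dd{\,d}

\begin{document}

\title{The Curve Shortening Flow Decreases the Loewner Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wang described the Loewner energy of a Jordan curve by the Dirichlet energies of the log-derivatives of its two uniformizing maps, and by the determinant of its Neumann jump operator. We use these descriptions to decide whether the curve shortening flow decreases the Loewner energy. In the plane and on the round sphere it does, strictly unless the curve is a circle, and we compute the dissipation exactly. In the hyperbolic plane it need not.

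We then show that the planar flow also decreases the M\"obius energy, the $L^2$ norm of the Cauchy projection, the Grunsky norm and Ahlfors' quasicircle constant. Integrating the dissipation in time gives a formula for the Loewner energy of non-smooth curves, and a parabolic characterization of Weil-Petersson quasicircles.
\end{abstract}

\section{Introduction}

\subsection*{Background on Loewner energy and flows of curves}

The Loewner energy $I^L(\g)\in[0,\infty]$ of a Jordan curve $\g$ is the Dirichlet energy of its driving function \cite{RW}. It is M\"obius invariant and is zero exactly for circles. Let $f:\m D\to D$ and $g:\m D^*\to D^*$ be conformal maps from the inside and outside of the unit circle onto the inside and outside of $\g\subset\m C$, with $g(\infty)=\infty$. Wang \cite{W} proved that
\begin{equation}\label{eq_wang}
I^L(\g)=\frac1\pi\int_{\m D}\abs{\frac{f''}{f'}}^2\dd\z^2+\frac1\pi\int_{\m D^*}\abs{\frac{g''}{g'}}^2\dd\z^2+4\log\abs{\frac{f'(0)}{g'(\infty)}},
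\end{equation}
where $d\z^2$ is the area measure. The right-hand side is $1/\pi$ times the universal Liouville action of Takhtajan and Teo \cite{TT}, and is finite precisely for Weil-Petersson quasicircles. She also showed that, for smooth curves on the sphere, $I^L$ is a constant minus $12\log(\det\Delta_D\det\Delta_{D^*})$. This product of Dirichlet determinants had been studied by Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM}.

Several deformations are known to round off a curve while decreasing its energy. Gradient-like flows were already constructed in \cite{BFKM}. The equipotentials of the curve provide another example \cite{VW}, and so does the Weil-Petersson gradient flow \cite{BBVW}. In each case the velocity at one point depends on the whole curve.

The standard way to round off a curve is local. Under the \emph{curve shortening flow}, every point moves with the curvature vector as its velocity. Gage and Hamilton \cite{GH} and Grayson \cite{Gr} proved that a smooth Jordan curve stays embedded and shrinks to a round point. Two scale invariant quantities that detect embeddedness are known to improve along the flow: Hamilton's isoperimetric ratio \cite{Ham} and Huisken's chord-arc ratio \cite{Hui} (see also \cite{AB}). Neither is M\"obius invariant. The closest earlier result of a conformal nature is due to Sobnack and Topping \cite{ST}, who showed that the modulus of the annulus between \emph{two} nested solutions increases.

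This paper settles the following problem: \emph{is the Loewner energy a Lyapunov function for the curve shortening flow?} It is the analogue for curves of the monotonicity of the determinant of the Laplacian under the Ricci flow on surfaces (see \cite{OPS,MW}). We have not seen it printed as a conjecture, and we know of no earlier answer, even for convex curves. The flow is not M\"obius invariant, and the answer turns out to depend on the ambient metric.

\subsection*{Dissipation of the Loewner energy}

Let $h$ be the map on $\m C\setminus\g$ equal to $f^{-1}$ on $D$ and to $g^{-1}$ on $D^*$. Let $S[h]=h'''/h'-\frac32(h''/h')^2$ be its Schwarzian derivative, and let $r=\abs{1-|h|^2}/|h'|$ be the conformal radius. Neither depends on the choice of $f$ and $g$.

\begin{thm}[see Theorem~\ref{thm_general}]\label{thm_main}
Let $(\g_t)$ be a smooth family of Jordan curves evolving by the curve shortening flow.
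\begin{enumerate}[(i)]
\item In the Euclidean plane,
\begin{equation}\label{eq_main}
\frac{d}{dt}I^L(\g_t)=-\frac1\pi\int_{\m C\setminus\g_t}\abs{S[h_t]'(z)}^2\,r_t(z)^2\dd z^2,
\end{equation}
and this is negative unless $\g_t$ is a circle.
\item On the round sphere, $\frac{d}{dt}I^L(\g_t)<0$ unless $\g_t$ is a circle.
\item In the hyperbolic plane, viewed as the Poincar\'e disk, there are convex curves whose Loewner energy initially increases.
\end{enumerate}
\end{thm}

By (ii), the curve shortening flow on the round sphere is gradient-like for the functional of \cite{BFKM}.

The starting point of the proof is the idea that drives \cite{W}: the energy is a sum of two one-sided Dirichlet energies, and the boundary terms involving the curvature cancel between the two sides. Here the terms that cancel are $\pm\int\k^3\dd s$, which have no sign. The new step concerns what remains. Seen from the unit circle, the curvature vector is the Lie bracket of the vector field $1/f'$ with its complex conjugate. One integration by parts then turns the contribution of each side into a perfect square.

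\subsection*{Relation to the Neumann jump operator and the Cauchy projection}

In \cite[Thm.~1.3]{W}, the energy is also written as a regularized determinant of the Neumann jump operator. The inverse of this operator has kernel $-\frac1{2\pi}\log|z-w|$. We will see that along the flow this kernel solves a linear heat equation generated by reparametrizations of the curve. This leads to many more monotone quantities. We consider three families of M\"obius invariants of a smooth curve.
\begin{itemize}
\item The Neumann-Poincar\'e eigenvalues $1>\l_1\ge\l_2\ge\dots\ge0$. They are the singular values of the Grunsky operator, and $I^L=-12\sum_k\log(1-\l_k^2)$, see \cite[Ch.~2]{TT}.
\item The singular values $\sigma_1\ge\sigma_2\ge\cdots$ of the Kerzman-Stein operator $\mathbf C-\mathbf C^*$ \cite{KS}, where $\mathbf C$ is the Cauchy projection on $L^2(\g,ds)$.
\item The Ptolemy constant
\[
P(\g)=\sup\frac{|z_1-z_2||z_3-z_4|+|z_2-z_3||z_4-z_1|}{|z_1-z_3||z_2-z_4|},
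\]
where the supremum is over distinct points of $\g$ in cyclic order. It is a form of Ahlfors' quasicircle constant \cite{Ahl}.
\end{itemize}

\begin{thm}\label{thm_spectral}
Along the curve shortening flow of a smooth Jordan curve in the plane, the following are non-increasing, for every $n\ge1$:
\[
\text{\rm(i)}\ -\sum_{k=1}^n\log(1-\l_k^2),\qquad\text{\rm(ii)}\ \sum_{k=1}^n\sigma_k,\qquad\text{\rm(iii)}\ P(\g_t).
\]
In particular, so are the Grunsky norm $\l_1$, the operator norm of $\mathbf C$, and the M\"obius energy of \cite{FHW}.
\end{thm}

Inequalities between the M\"obius and Loewner energies were recently obtained by Martino and Wang \cite{MaW}. We do not use them.

The proof of Theorem~\ref{thm_spectral} sums second variations over the tangential parts of constant vector fields, a device that goes back to Lawson and Simons \cite{LS}. The resulting two-point operator is of the kind used by Andrews \cite{And} for mean curvature flow. What we add is that, for plane curves, holomorphic functions of the chord solve the corresponding heat equation exactly.

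\subsection*{Relation to the Weil-Petersson class}

We say that a flow $(\g_t)_{0<t<T}$ of smooth Jordan curves \emph{starts from} a Jordan curve $\g$ if $\g_t\to\g$ uniformly, in suitable parametrizations, as $t\downarrow0$. Lauer \cite{Lau} proved that such a flow exists when $\g$ is rectifiable, which covers all curves of finite energy.

\begin{thm}\label{thm_rough}
Let $(\g_t)_{0<t<T}$ be a maximal curve shortening flow starting from a Jordan curve $\g\subset\m C$. Then
\[
I^L(\g)=\frac1\pi\int_0^T\!\!\int_{\m C\setminus\g_t}\abs{S[h_t]'}^2r_t^2\dd z^2\dd t .
\]
In particular, $\g$ is a Weil-Petersson quasicircle if and only if this integral is finite. In that case $\g_t\to\g$ in the Weil-Petersson topology as $t\downarrow0$.
\end{thm}

This adds a parabolic criterion to the characterizations collected by Bishop \cite{Bis}.

\medbreak
Section~\ref{sec_prelim} fixes the notation and lists the results that we quote. Sections~\ref{sec_var} and~\ref{sec_diss} prove Theorem~\ref{thm_main}. Section~\ref{sec_kernel} proves Theorem~\ref{thm_spectral} and is independent of the two preceding sections. Section~\ref{sec_WP} proves Theorem~\ref{thm_rough}, and Section~\ref{sec_informal} contains some heuristic comments.

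\section{Preliminaries and notation}\label{sec_prelim}

Jordan curves are oriented counterclockwise. For a smooth curve, $s$ is the arclength, $\tau$ the unit tangent and $\nu=-i\tau$ the outer normal. The curvature $\k$ is defined by $\partial_s\tau=i\k\tau$. For a smooth family of curves, $V$ denotes the component of the velocity along $\nu$, and a dot denotes $\partial_t$. The Euclidean curve shortening flow is $V=-\k$.

We treat the two sides of the curve together. The letter $\vp$ stands for $f$ or $g$, and in a formula with two signs the upper one refers to $f$. These maps are smooth up to the boundary. If we require $f_t'(0)>0$ and $g_t'(\infty)>0$, and keep $f_t(0)$ fixed for $t$ near a given time, then they also depend smoothly on $t$. Set
\[
\Theta=\z\frac{d}{d\z},\qquad b=1+\frac{\z\vp''}{\vp'},\qquad\mean{u}=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta})\dd\theta .
\]
On the unit circle, $\Theta$ acts as $-i\partial_\theta$, and for both maps
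\begin{equation}\label{eq_boundary}
\nu\circ\vp=\frac{\z\vp'}{|\vp'|},\qquad\Re b=|\vp'|\,\k\circ\vp .
\end{equation}
We omit the composition with $\vp$ from now on.

We will use the following results.

\begin{theorem}[{\cite[Thm.~8.1 with its proof, Lem.~8.2]{W}, \cite{RW}}]\label{thm_A}
Identity \eqref{eq_wang} holds for every Jordan curve in $\m C$. Moreover:
\begin{enumerate}[(a)]
\item If Jordan curves $\g^n$ converge uniformly to a Jordan curve $\g$, then $I^L(\g)\le\liminf I^L(\g^n)$.
\item If $I^L(\g)<\infty$, then $I^L(f(cS^1))\to I^L(\g)$ as $c\uparrow1$.
\item A curve of energy at most $E$ is a $K$-quasicircle, where $K$ depends only on $E$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{GH,Gr}]\label{thm_B}
The curve shortening flow of a smooth Jordan curve in $\m C$ consists of smooth Jordan curves. The enclosed area decreases at rate $2\pi$, and the flow exists until this area vanishes. After translation and rescaling, the curves then converge smoothly to a circle.
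\end{theorem}

We also use the avoidance principle: two solutions that are disjoint at some time remain disjoint.

\section{Variation of the two Dirichlet energies}\label{sec_var}

We split \eqref{eq_wang} as $I^L=\mc E_++\mc E_-$, where
\[
\mc E_+=\frac1\pi\int_{\m D}\abs{\frac{f''}{f'}}^2\dd\z^2+4\log|f'(0)|,\qquad
\mc E_-=\frac1\pi\int_{\m D^*}\abs{\frac{g''}{g'}}^2\dd\z^2-4\log|g'(\infty)|.
\]
First variation formulas for $I^L$ are known, see \cite{BFKM,TT,SW}. We derive the version that we need, since the computation is short and shows the cancellation between the two sides.

\begin{prop}\label{prop_oneside}
For a smooth family of Jordan curves with normal velocity $V$,
\[
\pm\dot{\mc E}_\pm=4\Re\mean{\frac{V}{|\vp'|}\,\z^2S[\vp]}+\frac2\pi\int_\g V\k^2\dd s .
\]
\end{prop}

\begin{proof}
Write $u=\log\vp'=\sum u_n\z^n$, where the sum is over $\pm n\ge0$. Then $b=1+\Theta u$ and
\[
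\pm\mc E_\pm=\sum n|u_n|^2+4\Re u_0 .
\]
Differentiating gives
\begin{equation}\label{eq_Edot}
\pm\dot{\mc E}_\pm=2\Re\mean{\dot u\,(\bar b-1)}+4\Re\mean{\dot u}=2\Re\mean{\dot u\,\bar b}+2\Re\mean{\dot u}.
\end{equation}

The function $H=\dot\vp/(\z\vp')$ is holomorphic in $\m D$, respectively in $\m D^*\cup\{\infty\}$. By \eqref{eq_boundary}, its real part on the circle is $\rho:=V/|\vp'|$. Differentiating $\dot\vp=\z\vp'H$ in $\z$, we find
\[
\dot u=Hb+\Theta H .
\]
At the center ($0$ or $\infty$) we have $b=1$ and $\Theta H=\Theta b=0$. The mean value property therefore gives $\Re\mean{\dot u}=\mean{\rho}$ and $\mean{H\,\Theta b}=0$. Hence
\[
\mean{\Theta H\;\bar b}=\mean{H\,\overline{\Theta b}}=\mean{(H+\bar H)\,\overline{\Theta b}}=2\mean{\rho\,\overline{\Theta b}},
\]
and \eqref{eq_Edot} becomes
\[
\pm\dot{\mc E}_\pm=2\mean{\rho\,\big(1+|b|^2+2\Re\Theta b\big)}.
\]

Since $S[\vp]=u''-u'^2/2$, we have $\z^2S[\vp]=\Theta b-(b^2-1)/2$. Thus
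\[
1+|b|^2+2\Re\Theta b=2\Re\big(\z^2S[\vp]\big)+2(\Re b)^2 .
\]
Finally, $4\mean{\rho(\Re b)^2}=\frac2\pi\int_\g V\k^2\dd s$ by \eqref{eq_boundary}.
\end{proof}

The last term in Proposition~\ref{prop_oneside} is the same for $f$ and $g$, so it drops out of the sum $\dot{\mc E}_++\dot{\mc E}_-$.

\begin{cor}\label{cor_var}
For a smooth family of Jordan curves with normal velocity $V$,
\[
\frac{d}{dt}I^L(\g_t)=4\Re\mean{\frac{V}{|f'|}\,\z^2S[f]}-4\Re\mean{\frac{V}{|g'|}\,\z^2S[g]}.
\]
\end{cor}

\section{The dissipation identity}\label{sec_diss}

We can treat the three model geometries at once. For the conformal metric $|dz|^2/\omega$, the geodesic curvature is $\sqrt\omega\,(\k-\frac12\partial_\nu\log\omega)$. The curve shortening flow of this metric therefore has Euclidean normal velocity
\begin{equation}\label{eq_Vomega}
V_\omega=-\omega\k+\tfrac12\partial_\nu\omega .
\end{equation}
This expression is linear in $\omega$. We first consider $\omega=|p|^2$, where $p$ is a polynomial of degree at most $2$. The pull-back of the M\"obius vector field $p\,\partial_z$ by $\vp$ has coefficient
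\[
F=\frac{p(\vp)}{\vp'}=\sum F_n\z^n .
\]
We write $F^+$ when $\vp=f$ and $F^-$ when $\vp=g$. The series of $F^+$ runs over $n\ge0$, and that of $F^-$ over $n\le2$.

The next lemma is the main step.

\begin{lem}\label{lem_bracket}
For $\vp=f$ and for $\vp=g$,
\[
\mean{\frac{V_{|p|^2}}{|\vp'|}\,\z^2S[\vp]}=-\frac12\sum_n n(n-1)(n-2)\,|F_n|^2 .
\]
\end{lem}

\begin{proof}
Let $Y=F/\z=p(\vp)/(\z\vp')$, so that $\Theta Y=p'(\vp)-bY$. By \eqref{eq_boundary}, on the circle,
\[
\Re(\bar Y\,\Theta Y)=\frac{\Re(\bar p\,p'\nu)-|p|^2\k}{|\vp'|}=\frac{V_{|p|^2}}{|\vp'|}.
\]
Since $\overline{\Theta Y}=-\Theta\bar Y$, the left-hand side is the bracket $\frac12(\bar Y\,\Theta Y-Y\,\Theta\bar Y)$. Put $S=S[\vp]$ and $q=\z^2S$. An integration by parts gives
\[
\mean{\frac{V_{|p|^2}}{|\vp'|}\,q}=\frac12\mean{\bar Y\,(2q\,\Theta Y+Y\,\Theta q)}=\frac12\mean{\bar F\,\z^3\,(2SF'+S'F)}.
\]

Locally, $(\vp')^{-1/2}$ and $\vp\,(\vp')^{-1/2}$ solve $y''+\frac12Sy=0$. The function $F$ is a linear combination of products of two such solutions. It therefore satisfies
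\begin{equation}\label{eq_third}
F'''+2SF'+S'F=0 .
\end{equation}
The mean above is thus $-\frac12\mean{\bar F\z^3F'''}$, and we conclude by Parseval's identity.
\end{proof}

Define
\begin{equation}\label{eq_Q}
Q_\g(p)=2\sum_n\abs{n(n-1)(n-2)}\,\big(|F_n^+|^2+|F_n^-|^2\big).
\end{equation}

\begin{lem}\label{lem_area}
We have $\displaystyle Q_\g(p)=\frac1\pi\int_{\m C\setminus\g}\abs{p\,S[h]'+2p'S[h]}^2r^2\dd z^2$.
\end{lem}

\begin{proof}
The integral of $|\z|^{2n-6}(1-|\z|^2)^2$ over $\m D$ for $n\ge3$, and over $\m D^*$ for $n\le-1$, equals $2\pi/|n(n-1)(n-2)|$. Each side of the curve therefore contributes
\[
\frac1\pi\int|F'''|^2\,(1-|\z|^2)^2\dd\z^2
\]
to \eqref{eq_Q}. The chain rule gives $S[\vp]=-S[h](\vp)\,\vp'^2$, so \eqref{eq_third} can be rewritten as
\[
F'''=\big(p\,S[h]'+2p'S[h]\big)(\vp)\;\vp'^2 .
\]
It remains to change variables, using $r(\vp(\z))=|\vp'(\z)|\,\abs{1-|\z|^2}$.
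\end{proof}

\begin{thm}\label{thm_general}
Let $\omega=\sum_jc_j|p_j|^2$ be a finite sum, where $c_j\in\m R$ and the $p_j$ are polynomials of degree at most $2$. Suppose that smooth Jordan curves $\g_t\subset\{\omega>0\}$ evolve by the curve shortening flow of the metric $|dz|^2/\omega$. Then
\[
\frac{d}{dt}I^L(\g_t)=-\sum_jc_j\,Q_{\g_t}(p_j).
\]
\end{thm}

\begin{proof}
By linearity of \eqref{eq_Vomega} and of Corollary~\ref{cor_var}, it suffices to compute the variation of $I^L$ for the velocity $V_{|p|^2}$. By Lemma~\ref{lem_bracket}, it equals
\[
-2\sum_{n\ge0}n(n-1)(n-2)|F_n^+|^2+2\sum_{n\le2}n(n-1)(n-2)|F_n^-|^2 .
\]
The factor $n(n-1)(n-2)$ is non-negative in the first sum and non-positive in the second. The total is therefore $-Q_\g(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
(i) Taking $\omega=1$ and using Lemma~\ref{lem_area} gives \eqref{eq_main}. If $Q_\g(1)=0$, then $1/g'$ is constant by \eqref{eq_Q}. Hence $g$ is affine and $\g$ is a circle.

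(ii) Near a given time, project stereographically from a point off the curve. Then $\omega=\frac14(1+2|z|^2+|z|^4)$, so that $\frac{d}{dt}I^L\le-\frac14Q_{\g_t}(1)$.

(iii) For the Poincar\'e disk, $\omega=\frac14(1-2|z|^2+|z|^4)$. Fix $0<R<1$ and let $\g$ be the ellipse given by $g(\z)=R(\z+\eps/\z)$, which is convex in both metrics for small $\eps$. Its interior map is $f(\z)=R(\z+\eps\z^3)+O(\eps^2)$ in $C^\infty(\overline{\m D})$. Up to $O(\eps^2)$, we obtain
\[
\begin{array}{c|ccc}
p&1&z&z^2\\\hline
F^+&R^{-1}(1-3\eps\z^2)&\z-2\eps\z^3&R(\z^2-\eps\z^4)\\
F^-&R^{-1}(1+\eps\z^{-2})&\z+2\eps\z^{-1}&R(\z^2+3\eps)
\end{array}
\]
So up to $O(\eps^3)$ we have $Q_\g(1)=48\eps^2R^{-2}$, $Q_\g(z)=96\eps^2$ and $Q_\g(z^2)=48\eps^2R^2$. Theorem~\ref{thm_general} gives
\[
\frac{d}{dt}\Big|_{t=0}I^L(\g_t)=12\eps^2\,(4-R^2-R^{-2})+O(\eps^3).
\]
This is positive for $R=3/4$ and small $\eps\ne0$.
\end{proof}

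Let us add two remarks.
\begin{itemize}
\item Theorem~\ref{thm_general} also gives monotonicity for Hamilton's cigar, $\omega=1+|z|^2$, and for the King-Rosenau metrics, $\omega=1+2\mu|z|^2+|z|^4$ with $\mu\ge1$.
\item The contribution of $D$ to \eqref{eq_main} can vanish for curves other than circles. For the Angenent oval $\cos y=e^t\cosh x$, the map $h$ is a multiple of $\tanh(z/2)$ in $D$, and its Schwarzian is constant.
\end{itemize}

\section{The Neumann jump operator and the Cauchy projection}\label{sec_kernel}

In this section the flow is Euclidean. We parametrize it by $z=z(t,x)$, $x\in\m R/2\pi\m Z$, in such a way that $\dot z=i\k\tau$. Primes denote derivatives in the parameter. To a smooth parametrized Jordan curve $z$ we attach two real kernels,
\[
k[z](x,y)=\log\abs{\frac{z(x)-z(y)}{e^{ix}-e^{iy}}},\qquad
a[z](x,y)=\frac1\pi\Im\frac{\sqrt{z'(x)}\sqrt{z'(y)}}{z(y)-z(x)},
\]
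where $\sqrt{z'}$ is a continuous branch on $\m R$. Both extend smoothly to $\m R^2$ and depend smoothly on $z$. For $a$, this holds because the fraction is $1/(y-x)$ plus a smooth function near the diagonal, and changes sign when $x$ or $y$ is shifted by $2\pi$.

At a fixed time, let
\[
X_1=(\Re\tau)\,\partial_s,\qquad X_2=(\Im\tau)\,\partial_s
\]
be the tangential parts of the two constant unit vector fields. Let $\eta^1_\eps$ and $\eta^2_\eps$ be the flows that they generate on the parameter circle.

\begin{prop}\label{prop_heat}
For $K=k$ and for $K=a$,
\begin{equation}\label{eq_heat}
\partial_tK[z]=\sum_{j=1}^2\frac{\partial^2}{\partial\eps^2}\Big|_{\eps=0}K[z\circ\eta^j_\eps].
\end{equation}
\end{prop}

\begin{proof}
By continuity we may work off the diagonal. It suffices to prove \eqref{eq_heat} for the locally defined complex kernels
\[
K_0=\log(z(x)-z(y)),\qquad K_{1/2}=\frac{\sqrt{z'(x)}\sqrt{z'(y)}}{z(y)-z(x)},
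\]
and then to take real and imaginary parts.

For $m\in\{0,1/2\}$ and a complex vector field $\xi=\xi(x)\partial_x$, set
\[
L_\xi=\xi(x)\partial_x+\xi(y)\partial_y+m\big(\xi'(x)+\xi'(y)\big).
\]
The map $\xi\mapsto L_\xi$ is complex linear and preserves brackets. The right-hand side of \eqref{eq_heat} is $(L_{X_1}^2+L_{X_2}^2)K_m$. Since $K_m$ depends holomorphically on $z$, the chain rule shows that $L_\xi K_m$ is the first variation of $K_m$ under $\delta z=\xi z'$, also when $\xi$ is complex.

Now take $X=X_1+iX_2=\tau\partial_s$ and $\bar X=\bar\tau\partial_s$. Then
\[
\bar Xz=1,\qquad[\bar X,X]=2i\k\,\partial_s .
\]
As $K_m$ is translation invariant, the first identity gives $L_{\bar X}K_m=0$. The second gives $\dot z=\frac12[\bar X,X]z$. Therefore
\begin{align*}
\partial_tK_m&=\tfrac12(L_{\bar X}L_X-L_XL_{\bar X})K_m\\
&=\tfrac12(L_{\bar X}L_X+L_XL_{\bar X})K_m=(L_{X_1}^2+L_{X_2}^2)K_m .\qedhere
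\end{align*}
\end{proof}

We call \emph{convex test functional} a function of the form
\[
\ell(z)=\Psi\big(\chi_1(K[z]),\dots,\chi_N(K[z])\big),
\]
where $K$ is $k$ or $a$, the $\chi_i$ are continuous real linear functionals on smooth functions, and $\Psi$ is smooth and convex on an open convex set.

\begin{lem}\label{lem_max}
Let $\mc M$ be a function of smooth Jordan curves which does not depend on the parametrization and is continuous along the flow. Suppose that for every $z$ there is a convex test functional $\ell$ such that $\ell(z)=\mc M(z)$ and $\ell\le\mc M$ near $z$. Then $\mc M$ is non-increasing along the flow.
\end{lem}

\begin{proof}
Fix $t$ and choose $\ell$ for $z=z(t,\cdot)$. Since $\mc M(z\circ\eta^j_\eps)=\mc M(z)$, the function $\eps\mapsto\ell(z\circ\eta^j_\eps)$ has a local maximum at $0$. The convexity of $\Psi$ and \eqref{eq_heat} give, at $\eps=0$,
\[
0\ge\sum_j\partial_\eps^2\,\ell(z\circ\eta^j_\eps)\ge\sum_i\partial_i\Psi\;\chi_i\Big(\sum_j\partial_\eps^2K[z\circ\eta^j_\eps]\Big)=\partial_t\,\ell(z).
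\]
For $t'<t$ close to $t$, we have $\mc M(\g_t)-\mc M(\g_{t'})\le\ell(z(t,\cdot))-\ell(z(t',\cdot))$. So the continuous function $t\mapsto\mc M(\g_t)$ has a non-positive upper left Dini derivative everywhere. It is therefore non-increasing.
\end{proof}

To apply this lemma to the $\l_k$, we express them through the kernel $k$. Let $\mc H$ be the space $H^{1/2}(\g)$ modulo constants. Let $\mc D_+$ and $\mc D_-$ be the Dirichlet forms of the bounded harmonic extensions to $D$ and $D^*$. Their sum $N=\mc D_++\mc D_-$ is the form of the Neumann jump operator, and we use it as the inner product on $\mc H$. Define $\Lambda$ by
\[
\mc D_+-\mc D_-=N(\cdot,\Lambda\,\cdot).
\]
It is classical (see \cite{KPS}) that $\Lambda$ is compact and self-adjoint with $\|\Lambda\|<1$, and that its non-zero spectrum is symmetric. By definition its eigenvalues are $\pm\l_k$, and the sequence is completed by zeros if the rank is finite.

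We identify functions on $\g$ with functions of $x$, and introduce two complex bilinear forms:
\[
\Omega(\phi,\psi)=\int\phi\dd\psi,\qquad
\mc G_z(\phi,\psi)=-\frac1{2\pi}\iint\log|z(x)-z(y)|\dd\phi(x)\dd\psi(y).
\]
The first does not depend on $z$. The second is an affine function of $k[z]$.

\begin{lem}\label{lem_minmax}
The Hermitian form $\mc G_z(\phi,\bar\psi)$ is an equivalent inner product on $\mc H$, and
\[
-\frac12\sum_{k=1}^n\log(1-\l_k^2)=\max\;\log\frac{\det\big(\frac i2\Omega(\phi_j,\bar\phi_l)\big)_{j,l\le n}}{\det\big(\mc G_z(\phi_j,\bar\phi_l)\big)_{j,l\le n}} .
\]
The maximum is over all $\phi_1,\dots,\phi_n\in\mc H$ for which the matrix in the numerator is positive definite.
\end{lem}

\begin{proof}
Let $J_+$ be harmonic conjugation in $D$, and $J_-$ minus harmonic conjugation in $D^*$. Then $J_\pm^2=-1$, and Green's formula gives $\mc D_\pm(u,v)=\Omega(u,J_\pm v)$. Set $B=J_++J_-$, so that $N(u,v)=\Omega(u,Bv)$. Since $\Omega$ puts $\mc H$ in duality with itself, $B$ is invertible. It is real, and it is skew-adjoint because $N(Bu,v)=\Omega(Bu,Bv)$.

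We have $B\Lambda=J_+-J_-$. This operator anticommutes with $B$, so $\Lambda$ does too. From $(J_++J_-)^2+(J_+-J_-)^2=-4$ we then get
\[
(iB/2)^2=(1-\Lambda^2)^{-1}.
\]
Complex conjugation reverses the sign of the self-adjoint operator $iB/2$. Its $n$ largest eigenvalues are therefore $(1-\l_k^2)^{-1/2}$, $1\le k\le n$.

Let $u=-\frac1{2\pi}\int\log|\cdot-z(y)|\dd\phi(y)$ be the potential of $d\phi$. Then $N(v,u)=\Omega(v,\phi)$ for all $v$, which means that $\phi=Bu$. For $\phi=Bu$ and $\psi=Bv$ it follows that
\[
\mc G_z(\phi,\bar\psi)=N(u,\bar v),\qquad\tfrac i2\Omega(\phi,\bar\psi)=N\big(\tfrac i2Bu,\bar v\big).
\]
This proves the first claim. It also shows that the quotient in the statement is the determinant of a positive definite compression of $iB/2$ to an $n$-dimensional subspace. By the min-max principle, this determinant is at most the product of the $n$ largest eigenvalues. Equality holds for the span of the corresponding eigenvectors.
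\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_spectral}]
In each case we check the hypotheses of Lemma~\ref{lem_max}.

(i) Fix a maximizing family $(\phi_j)$ in Lemma~\ref{lem_minmax}, and let the curve vary. The logarithm of the quotient is a convex test functional, because $-\log\det$ is convex on positive definite matrices. The $\l_k$ are continuous in $t$ by the min-max principle, since $\mc G_z$ varies continuously in norm.

(ii) The operator $\mathbf C-\mathbf C^*$ has kernel
\[
\frac1{2\pi i}\Big(\frac{\tau(y)}{z(y)-z(x)}-\frac{\overline{\tau(x)}}{\overline{z(y)-z(x)}}\Big)
\]
with respect to arclength. The unitary map $u\mapsto\sqrt{z'}\,u\circ z$ conjugates it to the operator with kernel $a[z]$ on $L^2([0,2\pi])$. By Ky Fan's principle,
\[
\sum_{k=1}^n\sigma_k=\max\sum_{k=1}^n\iint a[z](x,y)\,u_k(x)\,v_k(y)\dd x\dd y,
\]
where $(u_k)$ and $(v_k)$ range over real orthonormal families. Any maximizer gives a linear test functional, and continuity in $t$ is clear.

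(iii) Write $e_{ij}=|e^{ix_i}-e^{ix_j}|$ and $k_{ij}=k[z](x_i,x_j)$. The quotient defining $P$ equals
\begin{equation}\label{eq_ptol}
\alpha\,e^{k_{12}+k_{34}-k_{13}-k_{24}}+\beta\,e^{k_{23}+k_{41}-k_{13}-k_{24}},
\end{equation}
where $\alpha=e_{12}e_{34}/(e_{13}e_{24})$ and $\beta=e_{23}e_{41}/(e_{13}e_{24})$. For fixed points $x_i$ this is a convex test functional, and it is at least $1$ by Ptolemy's inequality. We must show that the supremum is attained.

Ptolemy's theorem for the unit circle gives $\alpha+\beta=1$. The two exponents in \eqref{eq_ptol} are double differences of a smooth function, so they are $O(e_{23}e_{41})$ and $O(e_{12}e_{34})$ respectively. Moreover,
\[
\alpha\,e_{23}e_{41}=\beta\,e_{12}e_{34}\le\min(e_{23}e_{41},\,e_{12}e_{34}).
\]
Hence \eqref{eq_ptol} tends to $1$ when two consecutive points merge, locally uniformly in $t$. It follows that the supremum is attained at four distinct points and is continuous in $t$.

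\smallskip
It remains to prove the last sentence of the theorem. The Grunsky norm is covered by (i) with $n=1$. Since $\mathbf C$ is idempotent, $\|\mathbf C\|^2=1+\sigma_1^2$, which is covered by (ii).

For the M\"obius energy $E$, let $\vartheta$ be the argument of $\tau(x)\tau(y)/(z(x)-z(y))^2$. The cosine formula of Doyle and Schramm (see \cite{KuS}) reads
\[
E=4+\iint\frac{1-\cos\vartheta}{|z(x)-z(y)|^2}\dd s\dd s=4+2\pi^2\sum_k\sigma_k^2 ,
\]
where the second equality is the observation of Barrett and Bolt \cite{BB}. By (ii), the sequence $(\sigma_k)$ at a later time is weakly majorized by the sequence at an earlier time. As $\sigma\mapsto\sigma^2$ is convex and increasing, $\sum\sigma_k^2$ cannot increase.
\end{proof}

\section{Weil-Petersson initial curves}\label{sec_WP}

We now remove the smoothness assumption on the initial curve. We follow the approximation by equipotentials used in \cite[Sect.~8]{W}. Below, $|\cdot|$ also denotes the area of a domain.

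\begin{prop}\label{prop_initial}
If $(\g_t)_{0<t<T}$ is a curve shortening flow starting from a Jordan curve $\g$, then $I^L(\g_t)\to I^L(\g)$ as $t\downarrow0$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm_A}(a), it suffices to show that $I^L(\g_t)\le I^L(\g)$ for each $t>0$. We may assume that $I^L(\g)<\infty$. Then $\g$ is a quasicircle and has zero area. The domain $D_t$ enclosed by $\g_t$ thus satisfies $|D_t|\to|D|$ as $t\downarrow0$, and so $|D_t|=|D|-2\pi t$.

Take $c_n\uparrow1$ and $\g^n=f(c_nS^1)$. Let $\g^n_t$ be the flow of the smooth curve $\g^n$, and let $D^n_t$ be its interior. For fixed $n$ and small times, $\g^n_t$ lies inside $\g_t$, and by the avoidance principle it stays inside. Now fix $t\in(0,T)$. By Theorem~\ref{thm_B}, $\g^n_t$ is defined for large $n$, and
\begin{equation}\label{eq_areas}
D^n_t\subset D_t,\qquad|D^n_t|=|D^n_0|-2\pi t\longrightarrow|D_t| .
\end{equation}
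Theorem~\ref{thm_main} and Theorem~\ref{thm_A}(b) give
\begin{equation}\label{eq_energies}
I^L(\g^n_t)\le I^L(\g^n)\longrightarrow I^L(\g).
\end{equation}

By Theorem~\ref{thm_A}(c), the $\g^n_t$ are $K$-quasicircles with $K$ independent of $n$. By \eqref{eq_areas}, they lie in a bounded set and their diameters are bounded below. Hence they are images of $S^1$ under $K$-quasiconformal maps of the sphere that send $1,i,-1$ to three uniformly separated points. Such maps form a compact family, so a subsequence of $\g^n_t$ converges uniformly to a quasicircle $\g'$.

Since $\g'$ has zero area, \eqref{eq_areas} shows that its interior $D'$ is contained in $\overline{D_t}$ and has area $|D_t|$. The open set $D_t\setminus\overline{D'}$ then has zero area, so it is empty. The two Jordan domains thus have the same closure, and $\g'=\g_t$. We conclude from Theorem~\ref{thm_A}(a) and \eqref{eq_energies} that $I^L(\g_t)\le I^L(\g)$.
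\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rough}]
The right-hand side of \eqref{eq_wang} is invariant under similarities and continuous under smooth convergence of curves. Theorem~\ref{thm_B} therefore implies that $I^L(\g_t)\to0$ as $t\uparrow T$. We integrate \eqref{eq_main} over $(t,T)$ and let $t\downarrow0$. Proposition~\ref{prop_initial} and monotone convergence give the formula.

Suppose now that $I^L(\g)<\infty$. Normalize $f_t$ and $f$ to take the same value at $0$, and all four maps to have positive derivative at the center. By Carath\'eodory's kernel theorem, $f_t\to f$ and $g_t\to g$ locally uniformly as $t\downarrow0$, and the logarithmic term in \eqref{eq_wang} converges. Each of the two integrals in \eqref{eq_wang} is lower semicontinuous by Fatou's lemma, and their sum converges by Proposition~\ref{prop_initial}. Hence each of them converges.

Pointwise convergence together with convergence of the norms gives $f_t''/f_t'\to f''/f'$ in $L^2(\m D)$. By \cite[Cor.~A.4]{TT}, this is convergence in the Weil-Petersson topology.
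\end{proof}

\section{An informal discussion}\label{sec_informal}

We close with a probabilistic reading of Proposition~\ref{prop_heat}. It is not used in the proofs.

In the representation of curvature flows by Soner and Touzi \cite{SoT}, a particle runs backward in time along the evolving curve. Its increment is the tangential projection of the increment of a planar Brownian motion $W$, that is,
\[
dZ=\tfrac12\,(dW+\tau^2\,d\overline W).
\]
If two particles are driven by the same $W$, the first term cancels in their difference. What is left is a multiple of $d\overline W$, so the chord joining them is a conformal martingale. The kernel $\log|z(x)-z(y)|$ at time $t$ is then an average of random reparametrizations of the initial kernel. If the Loewner energy is thought of as $-12\log\det$ of this kernel, as in \cite{W}, then its monotonicity is Jensen's inequality.

This argument applies to any convex functional of the kernel that is invariant under reparametrization, which explains why so many conformal measures of roundness decrease together. The Loewner energy stands out because its dissipation splits into one explicit square for each side of the curve. We have not determined all the metrics on the sphere for which Theorem~\ref{thm_main}(ii) holds.

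\end{document}
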